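\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\d{\delta}
\def\p{\partial}
\def\O{\Omega}
\def\G{\Gamma}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathcal H}
\def\A{\mathcal A}
\def\T{\mathcal T}
\def\N{\mathcal N}
\def\dv{{\rm div}\,}
\def\spt{{\rm spt}\,}

\title[Regularity for a two-phase flow problem]{Two-phase flow coupled with mean curvature flow:\\ regularity at almost every time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{two-phase fluid, Navier--Stokes equations, Brakke flow, partial regularity}

\begin{document}

\begin{abstract}
We prove a structure theorem of Leray type for Newtonian two-phase flow in $\R^3$, with equal densities and viscosities, whose interface moves by the fluid velocity plus its mean curvature and exerts surface tension. For data of any size there is a global weak solution whose interface, outside a closed null set of times, consists of finitely many disjoint $C^{2,\alpha}$ surfaces with constant integer multiplicities. The main tool is a two-point inequality for Brakke flows which keeps distinct sheets from touching.
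\end{abstract}

\maketitle

\section{Introduction}

We consider two incompressible Newtonian fluids of equal density and viscosity which fill $\R^3$. One of them occupies a bounded region $\O^+(t)$ with boundary $\G(t)$. The velocity $u$ and the pressure $\Pi$ obey
\begin{equation}
\p_tu+u\cdot\nabla u=\nu_0\Delta u-\nabla\Pi+\kappa_1H\,\H^2\lfloor_{\G(t)},\qquad \dv u=0,
\label{ns}
\end{equation}
and the normal velocity of the interface is
\begin{equation}
V_\G=(u\cdot n)n+\kappa_2H.
\label{law}
\end{equation}
Here $n$ is the outer unit normal, $H$ is the mean curvature vector, $\H^2$ is Hausdorff measure, and $\nu_0,\kappa_1,\kappa_2$ are positive constants. This system is the formal sharp interface limit of the Navier--Stokes/Allen--Cahn equations with constant mobility. Its smooth solutions satisfy
\begin{equation}
\frac d{dt}\Big\{\frac12\int|u|^2dx+\kappa_1\H^2(\G(t))\Big\}=-\nu_0\int|\nabla u|^2dx-\kappa_1\kappa_2\int_{\G(t)}|H|^2d\H^2 .
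\label{en}
\end{equation}

For a single fluid, Leray \cite{Leray} constructed a global weak solution which is regular outside a closed null set of times. Our purpose is to prove the corresponding statement for \eqref{ns}--\eqref{law}; see Theorem \ref{main}. Two kinds of singularities have to be passed: those of the velocity and those of the interface. The bounds given by \eqref{en} are supercritical for the transport term in \eqref{law}. Thus nothing is known about the distance between sheets of the interface once the velocity has been singular, and we cannot assume that the interface has unit density. We need a regularity argument which requires no initial separation of sheets.

That argument rests on the functional $\iint K_\e(x-y)\,d\mu_t(x)d\mu_t(y)$, where $\mu_t$ is the area measure of the interface and $K_\e$ is supported in a ball of radius $\e$. The functional detects sheets at distance less than $\e$ from each other. We choose $K_\e$ subharmonic away from the origin, with a Newtonian singularity at the origin. The time derivative then contains the term $-\iint\Delta K_\e|P_x-P_y|^2$, where $P_x$ is the tangent plane. The point mass in $\Delta K_\e$ has the bad sign, but it does not contribute because the sheets do not cross. The remaining terms are bounded, uniformly in $\e$, by the square integrals of the second fundamental form and of a maximal function of $u$. The uniformity in $\e$ uses $\dv u=0$. The resulting inequality serves as a strong maximum principle for the gap between sheets, and it does not require any sheet to be followed in time.

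We now describe earlier work. Liu, Sato and Tonegawa \cite{LST} constructed global solutions in Brakke's sense for shear-thickening fluids with growth exponent $p>(d+2)/2$, $d=2,3$, which excludes Newtonian fluids. Liu and Tonegawa \cite{LT} recently treated the Newtonian case with equal viscosities for $d=2$. For $d=3$, Poiatti obtained rectifiable varifold solutions of De Giorgi type, leaving integrality open; see \cite[Section 1.3]{LT}. None of these works shows that the interface is ever a smooth surface again after a singularity. Regular solutions exist for a short time by Maekawa \cite{Maekawa} and Abels and Moser \cite{AM}, and Hensel and Liu \cite{HL} proved convergence of the phase field model while such a solution exists. For a given subcritical transport field, Kasai and Tonegawa \cite{KT} proved partial regularity under the hypothesis of unit density.

Without a fluid, Bamler and Kleiner \cite{BK} proved that the outermost flow of a closed surface in $\R^3$ is smooth at almost every time. Their proof controls the logarithm of the separation of sheets, starting from a smooth surface. Sun, Wang and Xue \cite{SWX} gave another proof of multiplicity one at the first singular time. We use \cite{BK} to build approximate solutions. We also borrow Leray's epochs of regularity, Ilmanen's use of the Gauss--Bonnet formula \cite{Ilmanen}, White's blow-up argument \cite{White}, and Hershkovits' idea of trapping the evolution of a Reifenberg flat set between smooth flows \cite{Hersh}. Two-point methods for curvature flows go back to Huisken \cite{Huisken}. Our integrated version is reminiscent of interaction Morawetz estimates.

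Section 2 fixes the notation and states the theorem. Section 3 constructs approximate solutions and their limit. The two-point inequality is proved in Section 4. In Section 5 it is used to show that sheets do not touch at almost every time. Section 6 shows that the flow is regular just after each such time, and completes the proof.

\section{Preliminaries and Main results}

From now on $\nu_0=\kappa_1=\kappa_2=1$. The letter $C$ denotes constants which may change from line to line.

\subsection{Function spaces}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. The space $W^{2,1}_q$ consists of the functions $f$ with $f,\nabla f,\nabla^2f,\p_tf\in L^q$. H\"older classes in space-time are parabolic. We fix a radially decreasing mollifier $\zeta_\d$ supported in $B_\d$. For a Radon measure $\mu$ put
\[D(\mu)=\sup_{x,r}\frac{\mu(B_r(x))}{\pi r^2}.\]
The Meyers--Ziemer inequality $\int|f|\,d\mu\le CD(\mu)\|\nabla f\|_1$ from \cite{MZ} gives
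\begin{equation}
\int|f|^q\,d\mu\le C_qD(\mu)\|f\|_{2q-2}^{q-1}\|\nabla f\|_2\qquad(2\le q<\infty).
\label{trace}
\end{equation}
Traces of $H^1$ functions on $\mu$ are defined by \eqref{trace} and density.

\subsection{Varifold notations}
We identify an integral $2$-varifold with its weight $\mu$. Its multiplicity is $\theta$, and $P=P_x$ is the orthogonal projection onto its tangent plane. We put $P^\perp=I-P$ and $v^\perp=P^\perp v$. The generalized mean curvature is defined by $\int P:\nabla v\,d\mu=-\int H\cdot v\,d\mu$, and it is normal \cite{Brakke}. Allard's compactness theorem and the constancy theorem \cite{Allard} are used freely.

Suppose that $\mu$ is integral with finite mass and $H\in L^2(\mu)$. Simon's monotonicity formula (\cite{Simon}, \cite[Appendix]{KS}) gives, for $r<R$ and $\eta>0$,
\begin{equation}
\frac{\mu(B_r(x))}{r^2}\le(1+\eta)\frac{\mu(B_R(x))}{R^2}+C_\eta\int_{B_R(x)}|H|^2d\mu.
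\label{simon}
\end{equation}
The density $\Theta(\mu,x)$ exists everywhere and is at least $1$ on $\spt\mu$. The support is compact, and $D(\mu)\le C\int|H|^2d\mu$.

Let $f\in C^1$. For a.e.\ $\lambda$, the first variation of $\mu\lfloor_{\{f>\lambda\}}$ differs from $-H\mu\lfloor_{\{f>\lambda\}}$ by a measure $\beta_\lambda$. For open $U$ and intervals $J$ we have \cite[4.10]{Allard}
\begin{equation}
\int_J|\beta_\lambda|(U)\,d\lambda\le\int_{U\cap\{f\in J\}}|P\nabla f|\,d\mu .
\label{slice}
\end{equation}

For a finite measure $\mu$ define
\[\A(\mu)=\inf\ \liminf_{i\to\infty}\int_{M_i}|A|^2d\H^2 .\]
The infimum is over sequences of smooth closed embedded surfaces $M_i$ of bounded area with $\H^2\lfloor_{M_i}\to\mu$ as Radon measures, and $A$ is the second fundamental form. The surfaces may be disconnected or empty. If $\int_{M_i}|A|^2$ is bounded, then so are the number and the diameters of the components of $M_i$ \cite{Simon}. After discarding components we may therefore assume that the $M_i$ lie in a fixed ball. In particular $\A$ is lower semicontinuous along sequences of bounded mass.

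If $\A(\mu)<\infty$, then $\mu$ is integral and has a second fundamental form $A$ in the sense of Hutchinson \cite{Hutch}, with $|H|\le C|A|$ and $\int|A|^2d\mu\le\A(\mu)$. This implies
\begin{equation}
\Big|\int P_x:(\nabla_xF)(x,P_x)\,d\mu\Big|\le C\int(|F|+|D_PF|)\,|A|\,d\mu
\label{hutch}
\end{equation}
for $C^1$ vector fields $F(x,P)$ compactly supported in $x$. The local $L^2$ norms of $A$ are lower semicontinuous under varifold convergence. If $A=0$, then \eqref{hutch} shows that the conditional measures of the varifold, given $P$, are invariant under translations along $P$. Hence an integral varifold with $A=0$ and $D(\mu)<\infty$ is a finite sum of affine planes with integer multiplicities.

\subsection{Weak formulation of the motion law}
A family $\{\mu_t\}_{t\in I}$ of measures of bounded mass is a \emph{flow transported by $b$} if $\mu_t$ is integral for a.e.\ $t$, if $H$ and $b$ belong to $L^2(d\mu_tdt)$ on compact time intervals, and if
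\begin{equation}
\mu_{t_2}(\phi)-\mu_{t_1}(\phi)\le\int_{t_1}^{t_2}\!\!\int(\nabla\phi-\phi H)\cdot(H+b^\perp)\,d\mu_tdt
\label{brakke}
\end{equation}
for all $t_1<t_2$ and $0\le\phi\in C^2_c(\R^3)$. As usual, \eqref{brakke} extends to time-dependent test functions, with the extra term $\p_t\phi$, and to test functions with bounded derivatives. The map $t\mapsto\mu_t$ is continuous outside a countable set.

Let $\rho=\rho_{y,s}=(4\pi(s-t))^{-1}\exp(-|x-y|^2/4(s-t))$. We call $\mu_t(\rho_{y,s})$ a \emph{Gaussian ratio} of $\mu_t$ at scale $\sqrt{s-t}$. The supremum of these ratios is comparable to $D(\mu_t)$. Since
\begin{equation}
\p_t\rho+P:\nabla^2\rho=-|P^\perp\nabla\rho|^2/\rho\le0,
\label{heat}
\end{equation}
inequality \eqref{brakke} yields Huisken's formula in the form
\begin{equation}
\mu_t(\rho)\Big|_{t_1}^{t_2}+\frac12\int_{t_1}^{t_2}\!\!\int\rho\Big|H-\frac{P^\perp\nabla\rho}\rho\Big|^2d\mu_tdt\le\frac12\int_{t_1}^{t_2}\!\!\int\rho|b|^2d\mu_tdt .
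\label{huisken}
\end{equation}
We have $\int\rho^2d\mu_t\le CD(\mu_t)/(s-t)$. Together with \eqref{trace} for $q=4$ and H\"older's inequality, this bounds the right-hand side of \eqref{huisken} by
\begin{equation}
C\sup_tD(\mu_t)\,\sup_t\|b\|_6^{3/2}\Big(\int_{t_1}^{t_2}\|\nabla b\|_2^2dt\Big)^{1/4}(t_2-t_1)^{1/4}.
\label{err}
\end{equation}

The genus of a disconnected surface is the sum of the genera of its components. We need the following facts about the outermost mean curvature flow.

\begin{thm}\label{bk}
Let $F\subset\R^3$ be a compact region with smooth boundary. There are compact sets $F_s$, $s\ge0$, with $F_0=F$, and a flow $\{\lambda_s\}$ transported by $0$ with $\lambda_0=\H^2\lfloor_{\p F}$, such that the following hold.
\begin{enumerate}
\item Almost every $s$ is regular. That is, $\p F_s$ is a smooth closed embedded surface, possibly empty, whose genus is at most that of $\p F$, and $\lambda_s=\H^2\lfloor_{\p F_s}$.
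\item For regular $s'<s$ and $\phi\in C_c(\R^3)$,
$\big|\int_{F_s}\phi-\int_{F_{s'}}\phi\big|\le\int_{s'}^s\int|\phi||H|\,d\lambda_\sigma d\sigma$.
\end{enumerate}
\end{thm}

Part (1) is contained in \cite[Theorem 1.1]{BK}, \cite[Theorem A.1]{HMW} and \cite[Theorem C10]{HW}. The space-time boundary of $\{F_s\}$ is a smooth mean curvature flow outside a closed set of dimension at most one \cite[Theorem 1.9]{BK}, so (2) follows from the divergence theorem.

\subsection{The main results}

\begin{thm}\label{main}
Let $u_0\in L^2(\R^3)^3$ be divergence free, and let $\O^+(0)\subset\R^3$ be a bounded open set with $C^1$ boundary. Put $E_0=\frac12\|u_0\|_2^2+\H^2(\p\O^+(0))$. There exist
\begin{enumerate}
\item[(a)] a divergence free $u\in L^\infty(0,\infty;L^2)$ with $\nabla u\in L^2(\R^3\times(0,\infty))$,
\item[(b)] an open set $\mathcal R\subset(0,\infty)$ whose complement has Lebesgue measure zero,
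\item[(c)] integral varifolds $\mu_t$ and bounded open sets $\O^+(t)$ for $t\in\mathcal R$,
\end{enumerate}
with the following properties.
\begin{enumerate}
\item[(i)] For every divergence free $v\in C^\infty_c(\R^3\times[0,\infty))^3$,
\[\int_0^\infty\!\!\!\int-u\cdot\p_tv+(u\cdot\nabla u)\cdot v+\nabla u:\nabla v\,dxdt=\int u_0\cdot v(0)\,dx+\int_0^\infty\!\!\!\int H\cdot v\,d\mu_tdt .\]
\item[(ii)] For every $T\in\mathcal R$,
\[\frac12\|u(T)\|_2^2+\mu_T(\R^3)+\int_0^T\|\nabla u\|_2^2\,dt+\int_0^T\!\!\int|H|^2d\mu_tdt\le E_0 .\]
\item[(iii)] For every $\phi\in C^\infty_c(\R^3\times[0,\infty))$,
\[-\int_0^\infty\!\!\!\int_{\O^+(t)}\!(\p_t\phi+u\cdot\nabla\phi)\,dxdt=\int_{\O^+(0)}\!\phi(0)\,dx+\int_0^\infty\!\!\!\int_{\p\O^+(t)}\!\phi\,H\cdot n\,d\H^2dt .\]
\item[(iv)] On each component of $\mathcal R$ there are finitely many disjoint closed connected embedded surfaces $\G_j(t)$ and positive integers $m_j$, independent of $t$, such that
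\[\mu_t=\sum_jm_j\,\H^2\lfloor_{\G_j(t)} .\]
Each $\G_j$ is locally of class $C^{2,\alpha}$ for all $\alpha<1$ and satisfies \eqref{law} in the classical sense. The boundary $\p\O^+(t)$ is a union of some of the $\G_j(t)$.
\item[(v)] The velocity is locally of class $C^\alpha$ in $\R^3\times\mathcal R$ for all $\alpha<1$, and it is smooth in $x$ away from the $\G_j(t)$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not prove that $m_j=1$. As for the solutions of \cite{LST,LT}, the surface tension is carried by the varifold. The theorem says that any folding at a time in $\mathcal R$ affects whole components: there are no cusps, no branching and no contact between distinct sheets. By (iii), the phase boundary cannot disappear instantaneously.
\end{rem}

\begin{rem}
Other positive values of $\nu_0,\kappa_1,\kappa_2$ change only the constants. The equality of the two viscosities is used in Lemma \ref{epoch} and in the proof of (v). We do not treat unequal viscosities.
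\end{rem}

\section{Existence of approximate solution}

Let $\mathfrak g$ be the genus of $\p\O^+(0)$. For $0<\d<1$ choose a smooth compact region $F^\d$ whose boundary has genus $\mathfrak g$ and area at most $\H^2(\p\O^+(0))+\d$, in such a way that $F^\d\to\O^+(0)$ in $L^1$ as $\d\to0$. Note that $H\mu=\dv(P\mu)$.

\begin{prop}\label{approx}
For each $\d$ there are a field $u$, a flow $\{\mu_t\}_{t\ge0}$ transported by $b=\zeta_\d*u$, and characteristic functions $\chi_t$ such that
\begin{equation}
\p_tu+b\cdot\nabla u=\Delta u-\nabla\Pi+\zeta_\d*\dv(P\mu_t),\qquad\dv u=0,\qquad u(0)=u_0 .
\label{reg}
\end{equation}
The inequality in Theorem \ref{main}(ii) holds for all $T$ with $E_0+\d$ in place of $E_0$, and $D(\mu_t)$ is locally bounded. Moreover $|\nabla\chi_t|\le\mu_t$ for a.e.\ $t$, and
\begin{gather}
\int_0^T\A(\mu_t)\,dt\le E_0+1+8\pi\mathfrak gT,\label{gb}\\
\Big|\int_0^\infty\!\!\!\int\chi(\p_t\phi+b\cdot\nabla\phi)\,dxdt+\int_{F^\d}\phi(0)\,dx\Big|^2\le(E_0+1)\int_0^\infty\!\!\!\int\phi^2d\mu_tdt\label{phase}
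\end{gather}
for $\phi\in C_c^\infty(\R^3\times[0,\infty))$.
\end{prop}

\begin{proof}
\emph{Step 1: a splitting scheme.} Fix $T$ and a small $\tau>0$. Put $t_0=0$ and $F^0=F^\d$. Suppose that $t_k$, $u(t_k)$ and a smooth region $F^k$ are given, with $\frac12\|u(t_k)\|_2^2+\H^2(\p F^k)\le E_0+2$. Apply Theorem \ref{bk} to $F^k$, obtaining $F^k_s$ and $\lambda^k_s$. Let
\[Q(s)=\tau^2+\int_0^s\!\!\int|H|^2d\lambda^k_\sigma d\sigma\le E_0+3 .\]
There is a regular time $s_k\in[\tau,\sqrt\tau]$ with
\begin{equation}
s_k\int|H|^2d\lambda^k_{s_k}\le6Q(s_k).
\label{sample}
\end{equation}
Otherwise $Q'>6Q/s$ a.e.\ on this interval, which gives $Q(\sqrt\tau)\ge1/\tau$.

Put $t_{k+1}=t_k+s_k$. For $t\in[t_k,t_{k+1})$ let $\mu_t=\lambda^k_{t-t_k}$ and $\hat\mu_t=\lambda^k_{s_k}$, and let $\chi_t$ be the characteristic function of $F^k_{t-t_k}$. On this interval solve \eqref{reg} with $\hat\mu_t$ in place of $\mu_t$. This is Leray's regularized system with a given smooth force, so it has a unique solution, which satisfies the energy equality. Let $F^{k+1}$ be the image of $F^k_{s_k}$ under the flow of $b$ from $t_k$ to $t_{k+1}$.

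All spatial derivatives of $b$ are bounded in terms of $\d$ and $\|u\|_2$. Hence
\begin{equation}
\int_{\p F^{k+1}}\phi\,d\H^2-\lambda^k_{s_k}(\phi)=\int_{t_k}^{t_{k+1}}\!\!\int(\nabla\phi-\phi H)\cdot b^\perp\,d\hat\mu_tdt+O(s_k^2).
\label{jump}
\end{equation}
For $\phi=1$, the integral on the right cancels the work $\iint H\cdot b\,d\hat\mu_tdt$ done on the fluid. By induction the scheme continues up to time $T$, and the energy inequality holds with right-hand side $E_0+\d+O(\sqrt\tau)$. Summing \eqref{sample} bounds $\int_0^T\int|H|^2d\hat\mu_tdt$ independently of $\tau$.

The genus never increases. The Gauss--Bonnet formula therefore gives $\A(\mu_t)\le\int|H|^2d\mu_t+8\pi\mathfrak g$ for a.e.\ $t$. By \eqref{jump}, inequality \eqref{brakke} holds up to an error $O(\sqrt\tau)$, with the terms containing $b$ integrated against $\hat\mu_t$. In the same way, Theorem \ref{bk}(2) and the identity
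\[\int_{F^{k+1}}\phi-\int_{F^k_{s_k}}\phi=\int_{t_k}^{t_{k+1}}\!\!\int_{F^k_{s_k}}b\cdot\nabla\phi\,dxdt+O(s_k^2)\]
give \eqref{phase} up to an error $O(\sqrt\tau)$.

\emph{Step 2: the limit $\tau\to0$.} Let $T\to\infty$ slowly. By the Aubin--Lions lemma, $u$ and $\chi$ converge in $L^2_{loc}$ along a subsequence, and $b$ converges locally uniformly. For $0\le\phi\in C_c^2$, the function $\mu_t(\phi)-Ct$ is nonincreasing up to $O(\sqrt\tau)$. By Helly's theorem we may assume that $\mu_t$ converges for every $t$. The same monotonicity shows that $\hat\mu_t$ has the same limit at every time at which the limit is continuous.

Fatou's lemma gives \eqref{gb}, the energy inequality, and the lower semicontinuity of $\iint\phi|H|^2$. For each $L$, the set of times at which $\int|H|^2d\mu_t$ or $\int|H|^2d\hat\mu_t$ exceeds $L$ has measure at most $C/L$. By Allard's theorem, both families therefore converge as varifolds, in measure with respect to $t$. Hence the terms linear in $H$, which are integrals of $P:\nabla v$, converge, and so do the terms $\nabla\phi\cdot b^\perp$. This proves \eqref{brakke}, \eqref{reg} and \eqref{phase}. Since $b$ is bounded, \eqref{huisken} and Gronwall's lemma show that $D(\mu_t)$ is locally bounded.
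\end{proof}

The next estimate does not depend on $\d$.

\begin{lemma}\label{epoch}
For each $M\ge1$ there is $\sigma(M)\in(0,1/M]$ with the following property. If $t_1>0$ and $\|u(t_1)\|_6+D(\mu_{t_1})\le M$, then for $0<t-t_1\le\sigma(M)$ and $6\le q<\infty$,
\[D(\mu_t)\le CM,\qquad\|u(t)\|_q\le C(M,q,E_0)(t-t_1)^{-1/4}.\]
\end{lemma}

\begin{proof}
Let $X$ and $D_*$ be the suprema of $\|u\|_6$ and $D(\mu_\cdot)$ on $[t_1,t]$. Both are finite, and $X$ is continuous in $t$. By \eqref{huisken} and \eqref{err},
\begin{equation}
D_*\le CM+CD_*X^{3/2}(t-t_1)^{1/4}.
\label{ep1}
\end{equation}
Duhamel's formula reads
\[u(t)=e^{(t-t_1)\Delta}u(t_1)+\int_{t_1}^t\mathcal O_{t-s}*\big(\zeta_\d*(P\mu_s)-b\otimes u\big)\,ds,\qquad|\mathcal O_s(x)|\le C(|x|+\sqrt s)^{-4}.\]
For any $\mu$ we have $\||\mathcal O_s|*\mu\|_\infty\le CD(\mu)/s$ and $\||\mathcal O_s|*\mu\|_1\le C\mu(\R^3)s^{-1/2}$. Interpolation and Young's inequality give
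\begin{equation}
\|u(t)\|_q\le CM(t-t_1)^{\frac3{2q}-\frac14}+C_q(D_*+E_0+1)(t-t_1)^{\frac1{2q}}+C_qX^2(t-t_1)^{\frac3{2q}}.
\label{ep2}
\end{equation}
A continuity argument using \eqref{ep1}, and \eqref{ep2} with $q=6$, gives $X\le CM$ and $D_*\le CM$ for a time depending only on $M$ and $E_0$. Then \eqref{ep2} gives the bound for every $q$.
\end{proof}

We say that a flow transported by a divergence free field $b$ is \emph{controlled} on a compact interval $I$ if, for all $2\le q<\infty$,
\begin{equation}
\sup_{t\in I}\big(\mu_t(\R^3)+D(\mu_t)+\|b\|_q\big)+\int_I\big(\|\nabla b\|_2^2+\A(\mu_t)\big)\,dt<\infty .
\label{control}
\end{equation}

\begin{prop}\label{limit}
There are a sequence $\d_i\to0$, an open set $\mathcal G\subset(0,\infty)$ of full measure, and a limit $(u,\mu,\chi)$ of the solutions $(u^i,\mu^i,\chi^i)$ of Proposition \ref{approx}, with the following properties.
\begin{enumerate}
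\item The fields $u^i$ and $b_i=\zeta_{\d_i}*u^i$ converge to $u$ in $L^2_{loc}$, and $\mu^i_t\to\mu_t$ for every $t\in\mathcal G$.
\item On each compact interval $I\subset\mathcal G$, the bound \eqref{control} holds for $(\mu^i,b_i)$ uniformly in $i$, and $\mu$ is a controlled flow transported by $u$.
\item Parts (i) and (ii) of Theorem \ref{main} hold with $\mathcal G$ in place of $\mathcal R$. The limit $\chi$ is a characteristic function with $|\nabla\chi_t|\le\mu_t$ for a.e.\ $t$, and \eqref{phase} holds with $u$ and $\O^+(0)$ in place of $b$ and $F^\d$.
\end{enumerate}
\end{prop}

\begin{proof}
The energy inequality bounds $\int_0^\infty(\|u^i\|_6^2+D(\mu^i_t))\,dt$. For each $M\in\mathbb N$, divide $(0,\infty)$ into intervals of length $\sigma(M)/2$. Call one of them good for $i$ if the preceding one contains a time with $\|u^i\|_6+D(\mu^i_t)\le M$. The other intervals have total length at most $C/M$. Along a diagonal subsequence, each interval is either eventually good or eventually not good. Let $\mathcal G$ be the union, over all $M$, of the interiors of the eventually good intervals. It has full measure, and Lemma \ref{epoch} and \eqref{gb} give the uniform bounds.

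We pass to the limit on $\mathcal G$ as in Step 2 above, with one change: $b_i$ no longer converges uniformly. Instead, \eqref{trace} with $q=2$ gives, for smooth $v$ and concentric balls $B\Subset B'$,
\begin{equation}
\int_I\!\int_B|b_i-v|^2d\mu^i_tdt\le C\|b_i-v\|_{L^2(B'\times I)}\|b_i-v\|_{L^2(I;H^1(B'))} .
\label{trconv}
\end{equation}
The same holds for $u$ and $\mu$. Thus $b_i$ and $u$ may be replaced by a mollification of $u$, with an arbitrarily small error. The masses are bounded and $\mathcal G$ has full measure, so the relations in (3) pass to the limit on the whole time axis.
\end{proof}

\section{The two-point inequality}

We first quantify the fact that a limit of embedded surfaces has no crossings. The proof is a version for surfaces of Glaeser's inequality $|h'|^2\le2h\sup|h''|$ for nonnegative functions.

\begin{lemma}\label{cross}
If $\A(\mu)<\infty$, then for all $r>0$
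\begin{equation}
\iint_{|x-y|<r}|P_x-P_y|^4\,d\mu\,d\mu\le CD(\mu)^3r^4\A(\mu).
\label{quartic}
\end{equation}
Moreover, $r^{-3}\iint_{|x-y|<r}|P_x-P_y|^2d\mu\,d\mu$ is at most $CD(\mu)^2(\mu(\R^3)\A(\mu))^{1/2}$ and tends to $0$ as $r\to0$.
\end{lemma}

\begin{proof}
First let $\mu$ be the area measure of a smooth closed embedded surface $M$. Put $I_R(x)=\int_{B_R(x)}|A(z)|\,|x-z|^{-1}d\mu(z)$. Let $x,y\in M$ satisfy $|x-y|<r$ and $\vartheta=|P_x-P_y|>0$. We claim that, with absolute constants $C$ and $L$,
\begin{equation}
\vartheta\le C\big(I_{4R}(x)+I_{4R}(y)\big),\qquad R=Lr/\vartheta .
\label{glaeser}
\end{equation}

Choose coordinates in which the two tangent planes are graphs with gradients $\pm\xi_0$, where $c\vartheta\le|\xi_0|\le1$. Write $p'$ for the horizontal projection of $p$. Let $p\in M$ be a point at which the slope is at most $3/2$, and let $e\in S^1$. Lift the segment $p'+\ell e$, $0\le\ell\le R$, to $M$, starting at $p$ and stopping if the slope reaches $2$. Distinct pairs $(\ell,e)$ give distinct points, so $\iint|A|\,d\ell\,de\le CI_{3R}(p)$. Consequently, for small $\eta$:
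\begin{itemize}
\item[$(*)$] If $I_{3R}(p)\le\eta\vartheta$, then outside a set of directions of measure $C\sqrt\eta$ the lift is not stopped, and along it the gradient of $M$ stays within $C\sqrt\eta\,\vartheta$ of its value at $p$.
\end{itemize}

Suppose that $I_{4R}(x)+I_{4R}(y)\le\eta^2\vartheta$, and apply $(*)$ at $x$ and at $y$. For $\xi$ in a set $Z$ filling at least half of the disc $|\xi-x'|<2r$, we obtain lifts $p(\xi)$ and $q(\xi)$ of $\xi$, within $9r$ of $x$ and $y$ respectively. For every $z$ we have $\int_Z|p(\xi)-z|^{-1}d\xi\le Cr^2|x-z|^{-1}$, and likewise for $q$. Hence some $\xi\in Z$ satisfies $I_{3R}(p)+I_{3R}(q)\le C\eta^2\vartheta\le\eta\vartheta$.

Now apply $(*)$ at $p$ and $q$. Their heights differ by at most $19r$. We can choose a direction which is admissible for both points and makes an angle of at most $\pi/4$ with either prescribed vector $\pm\xi_0$. With the right sign, the difference of the heights moves towards zero at a rate at least $c\vartheta$. If $L$ is large, the two lifts meet, and their tangent planes at the meeting point differ. This is impossible, and \eqref{glaeser} follows.

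Put
\[\mathcal M(x)=\sup_{\ell\ge r}\frac1{\ell^2}\int_{B_\ell(x)}|A|\,d\mu,\qquad D_r=\sup_x\sup_{\ell\ge r}\frac1\ell\int_{B_\ell(x)}\frac{d\mu(z)}{|x-z|}.\]
Then $I_{4R}\le I_r+CR\mathcal M$. Since $\vartheta$ is bounded, \eqref{glaeser} gives
\[\vartheta^4\le C\big(I_r(x)^2+I_r(y)^2+r^2\mathcal M(x)^2+r^2\mathcal M(y)^2\big).\]
Schur's test gives $\int I_r^2d\mu\le D_r^2r^2\int|A|^2d\mu$. Since $\mu(B_\ell)\le D_r\ell^2$ for $\ell\ge r$, the $L^2(\mu)$ bound for the centered maximal function gives $\int\mathcal M^2d\mu\le CD_r^2\int|A|^2d\mu$. This proves \eqref{quartic} for $M$, with $D_r$ in place of $D(\mu)$ and $\int|A|^2d\mu$ in place of $\A(\mu)$.

For general $\mu$, take surfaces $M_i\to\mu$ in a fixed ball as in the definition of $\A$. Their density ratios are bounded, so the singularity of $|x-z|^{-1}$ is uniformly integrable, and $\limsup_iD_r(M_i)\le CD(\mu)$. Varifold convergence gives \eqref{quartic}.

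Finally, let $\Psi_r(x)=r^{-3}\int_{B_r(x)}|P_x-P_y|^2d\mu(y)$. By \eqref{quartic}, $\int\Psi_r^2d\mu\le CD(\mu)^4\A(\mu)$. For an integral varifold with locally bounded first variation, $\Psi_r\to0$ $\mu$-a.e.\ \cite[5.7]{Brakke}. Hence $\Psi_r\to0$ in $L^1(\mu)$.
\end{proof}

In the rest of this section and in Section 5, $\mu$ is a controlled flow on $I$, transported by $u$. Constants may depend on the bounds in \eqref{control}.

Let $Y=(-\Delta)^{-1}{\rm curl}\,u$, so that $u={\rm curl}\,Y$. Let $g$ be the centered Hardy--Littlewood maximal function of $\nabla Y$, taken over dyadic radii. For every mollification $\tilde Y$ of $Y$ and all $x,y$,
\begin{equation}
|\nabla\tilde Y(x)|\le Cg(x),\qquad|\tilde Y(x)-\tilde Y(y)|\le C|x-y|\,(g(x)+g(y)).
\label{hajlasz}
\end{equation}
A maximum $\tilde g$ of finitely many of the averages defining $g$ satisfies $\|\tilde g\|_q\le C_q\|u\|_q$ and $\|\nabla\tilde g\|_2\le C\|\nabla u\|_2$. This follows from the Calder\'on--Zygmund and maximal theorems, as in \cite{Kinnunen}. By \eqref{trace} and monotone convergence,
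\begin{equation}
\int_I\!\int g^8\,d\mu_tdt<\infty .
\label{g8}
\end{equation}
We put $w=|A|+g$. Then $|H|+|u|\le Cw$ almost everywhere with respect to $d\mu_tdt$.

Define
\[K(z)=\frac{15}{2\pi}\,\frac{(1-|z|^{1/2})_+^4}{|z|},\qquad K_\e(z)=\e^{-2}K(z/\e).\]
The integral of $K_\e$ over a plane through the origin is $1$. Its radial derivative $K_\e'$ is negative for $0<|z|<\e$. For $z\ne0$,
\[\Delta K=\frac{15}{2\pi}|z|^{-5/2}(1-|z|^{1/2})_+^2(1+2|z|^{1/2})\ge0 .\]
Put $K_\e^\sharp=|\nabla K_\e|+|z||\nabla^2K_\e|$ and $\Lambda_\e=\e^{-1/2}|z|^{-3/2}1_{\{|z|<\e\}}$. Then
\begin{equation}
K_\e+|z||\nabla K_\e|\le C\Lambda_\e,\qquad(K_\e^\sharp)^2\le C\Lambda_\e\Delta K_\e,\qquad\Lambda_\e*\mu_t\le C .
\label{kernel}
\end{equation}
Writing $z=x-y$, we set
\begin{gather*}
\psi_\e(x)=\int K_\e(z)\,d\mu_t(y),\qquad\T_\e(x)=\int\Delta K_\e(z)\,|P_x-P_y|^2d\mu_t(y),\\
\N_\e(x)=\int\frac{|K_\e'(z)|}{|z|}\,|P_y^\perp z|^2d\mu_t(y).
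\end{gather*}
We also use the smooth kernel $K_\e^\sigma$, obtained by multiplying $K_\e$ by a smooth cutoff function of $|z|/(\sigma\e)$ which vanishes for $|z|\le\sigma\e$ and equals $1$ for $|z|\ge2\sigma\e$. The function $\psi^\sigma_\e=K^\sigma_\e*\mu_t$ differs from $\psi_\e$ by at most $C\sigma$.

\begin{prop}\label{two}
Let $\e=\e(t)>0$ be $C^1$ and nonincreasing. Let $\phi(x,t)\ge0$ be smooth and bounded, with bounded derivatives. Write $f^*(x)=\sup_{B_\e(x)}f$. Then, for $t_1<t_2$ in $I$,
\begin{multline}
\int\phi\,\psi_\e\,d\mu_t\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\phi\Big(\frac14\T_\e+\frac{|\e'|}\e\N_\e\Big)d\mu_tdt
\le\int_{t_1}^{t_2}\!\!\int\psi_\e\,(\p_t\phi+P:\nabla^2\phi)\,d\mu_tdt\\
+C\int_{t_1}^{t_2}\!\!\int\phi^*(w^2+|\e'|w)+|\nabla\phi|^*w\,d\mu_tdt .
\label{twopoint}
\end{multline}
The constant $C$ does not depend on $\e$.
\end{prop}

\begin{proof}
In this proof $K$ stands for $K_\e^\sigma(x-y)$, and $\phi$ is evaluated at $x$. The symbol $\iint$ denotes integration against $d\mu_t(x)d\mu_t(y)$, and a subscript indicates the point of evaluation. We write $\mathcal E$ for any term bounded by a constant times
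\[\iint\phi\,K^\sharp|P_x-P_y|\,(w_x+w_y)+\iint\Lambda_\e\big[\phi\,(w_x+w_y)^2+|\nabla\phi|\,(w_x+w_y)\big].\]

Apply \eqref{brakke} in each variable on a fine partition of $[t_1,t_2]$, and let the mesh tend to zero. Since $\mu_t$ is continuous at a.e.\ $t$, the increment of $\iint\phi K$ is at most the time integral of
\begin{equation}
\iint K\p_t\phi+\iint\phi\,\p_tK+\iint\phi\nabla K\cdot(H_x-H_y)+\iint\phi\nabla K\cdot(u_x^\perp-u_y^\perp)+\mathcal E .
\label{prod}
\end{equation}

\emph{The curvature term.} Integrating by parts in $x$ and in $y$ gives
\[\iint\phi\nabla K\cdot(H_x-H_y)=-\iint\phi\,\nabla^2K:(P_x+P_y)-\iint P_x\nabla\phi\cdot\nabla K .\]
A further integration by parts in $x$ shows that the last term, with its sign, equals $\iint K\,P_x:\nabla^2\phi+\mathcal E$. Integrating by parts first in $y$ and then in $x$, we find
\[\iint\phi\,\nabla^2K:(P_xP_y)=\iint\phi\,P_x\nabla K\cdot H_y=-\iint K(\phi H_x+P_x\nabla\phi)\cdot H_y=\mathcal E .\]
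We may therefore replace $P_x+P_y$ by $B=(P_x-P_y)^2$.

Let $\omega=\frac12|P_x-P_y|^2$. Since $P_y^\perp$ has rank one, $P_y^\perp BP_y^\perp=\omega(I-P_y)$. The matrices $B$ and $\nabla^2K$ are symmetric, so
\[\nabla^2K:B=\omega\,\Delta K+\nabla^2K:(P_yZ),\qquad Z=B+BP_y^\perp-\omega I .\]
The matrix $Z$ is a polynomial in $(P_x,P_y)$, and $|Z|+|D_{P_y}Z|\le C|P_x-P_y|$. Apply \eqref{hutch} in $y$ to the field $Z\nabla K$. It shows that $\iint\phi\,\nabla^2K:(P_yZ)=\mathcal E$. Altogether,
\begin{equation}
\iint\phi\nabla K\cdot(H_x-H_y)=\iint K\,P_x:\nabla^2\phi-\frac12\iint\phi\,\Delta K\,|P_x-P_y|^2+\mathcal E .
\label{curvterm}
\end{equation}

\emph{The transport term.} We show that it is of type $\mathcal E$. Mollifications of $u$ converge in $L^2(\mu_t)$, so by \eqref{hajlasz} we may assume that $Y$ is smooth. Up to $\mathcal E$, the term equals $\iint\phi\,K'|z|^{-1}P_x^\perp z\cdot(u_x-u_y)$. Define
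\[F(x,y,P)=\frac{K'(z)}{|z|}\,\big(Y(x)-Y(y)\big)\times P^\perp z .\]
The operator $\nabla_x+\nabla_y$ annihilates functions of $z$, and $P^\perp F=0$. Hence
\[P:(\nabla_x+\nabla_y)F=\frac{K'}{|z|}\,P^\perp z\cdot(u_x-u_y).\]
By \eqref{hajlasz},
\[|F|+|D_PF|\le C|z||\nabla K|\,(g_x+g_y),\qquad|\nabla_yF|\le CK^\sharp(g_x+g_y).\]
Thus \eqref{hutch} in $x$ gives $\iint\phi\,P_x:\nabla_xF=\mathcal E$. For the other part,
\[\iint\phi\,P_x:\nabla_yF=-\iint\phi\,F\cdot H_y+\iint\phi\,(P_x-P_y):\nabla_yF=\mathcal E .\]

\emph{The change of scale.} We have $\p_tK=\frac{|\e'|}\e(2K+z\cdot\nabla K)$ and
\[2K+z\cdot\nabla K=P_y:\nabla_z(Kz)+\frac{K'}{|z|}|P_y^\perp z|^2 .\]
The first summand integrates in $y$ to $\int Kz\cdot H_y\,d\mu_t(y)$. Its contribution to \eqref{prod} is at most $C|\e'|\int\phi^*w\,d\mu_t$. The second summand gives the term $\N_\e$ in the limit $\sigma\to0$.

\emph{Conclusion.} On $\{|z|\ge2\sigma\e\}$, Young's inequality and \eqref{kernel} let us absorb the first part of $\mathcal E$ into half of the negative term in \eqref{curvterm}. On $\{\sigma\e\le|z|\le2\sigma\e\}$, the integrands containing $\Delta K$ or $K^\sharp$ are at most
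\[C\e^{-1}\big(|z|^{-3}|P_x-P_y|^2+|z|^{-1}(w_x+w_y)^2\big).\]
The space-time integral of this expression over that set tends to zero with $\sigma$, by Lemma \ref{cross} and dominated convergence in $t$. All remaining terms are bounded by the last line of \eqref{twopoint}, because $\Lambda_\e*\mu_t\le C$. Letting $\sigma\to0$ proves the proposition.
\end{proof}

We record one more estimate. In $P_x\nabla\psi_\e^\sigma$, write $P_x=(P_x-P_y)+P_y$ and integrate the second part by parts in $y$. The Cauchy--Schwarz inequality and \eqref{kernel} give
\begin{equation}
|P\nabla\psi^\sigma_\e|^2\le C\T_\e+CK_\e*(|H|^2\mu_t).
\label{grad}
\end{equation}

\section{Separation of sheets}

We first show that the multiplicity does not jump along a sheet.

\begin{lemma}\label{split}
For a.e.\ $t\in I$ and every $j\ge1$, the measure $W^j_t=\H^2\lfloor_{\{\theta=j\}}$ is an integral varifold whose generalized mean curvature is the restriction of $H$.
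\end{lemma}

\begin{proof}
Use \eqref{twopoint} with $\phi=1$ and constant $\e$. It bounds $\int_I\int\T_\e\,d\mu_tdt$ independently of $\e$. By Fatou's lemma, for a.e.\ $t$ there is a sequence $\e\to0$ along which $\int\T_\e\,d\mu_t$ is bounded.

Fix such a $t$, and put $f_\e=\psi_\e^\sigma$ with $\sigma=\e$. By \eqref{grad}, $P\nabla f_\e$ is bounded in $L^2(\mu_t)$. Also $f_\e\to\theta$ at every point with an approximate tangent plane. Let $J=(j-\frac34,j-\frac14)$. Then $\mu_t\{f_\e\in J\}\to0$, so \eqref{slice} provides levels $\lambda_\e\in J$ with $|\beta_{\lambda_\e}|(\R^3)\to0$. The sets $\{f_\e>\lambda_\e\}$ converge in $\mu_t$-measure to $\{\theta\ge j\}$. Hence $\mu_t\lfloor_{\{\theta\ge j\}}$ has mean curvature $H$. Taking differences proves the claim.
\end{proof}

Distinct sheets might still touch. The next proposition excludes this.

\begin{prop}\label{sep}
For a.e.\ $t_0\in I$, the support $\Sigma$ of $\mu_{t_0}$ is a closed topological surface, possibly empty, and $\mu_{t_0}=m\,\H^2\lfloor_\Sigma$ with a locally constant positive integer $m$. Moreover:
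\begin{itemize}
\item[(F)] Whenever $x_i\in\Sigma$ and $r_i\to0$, a subsequence of $(\Sigma-x_i)/r_i$ converges to a plane through the origin, locally in Hausdorff distance and in the sense of area measures with multiplicity one.
\end{itemize}
\end{prop}

\begin{proof}
Take an interior time $t_0$ at which $\mu_t$ is continuous and $\A(\mu_{t_0})<\infty$. We also require $t_0$ to be a Lebesgue point of $\A(\mu_t)$, and of $\int_B|A|^2d\mu_t$ for every ball $B$ with rational center and radius. Almost every time has these properties. Fix $x_0\in\Sigma$, and translate so that $(x_0,t_0)=(0,0)$. Let $\rho=\rho_{0,0}$, and use the variable $s=-\log|t|$ for $t<0$.

\emph{Step 1: blow-up at typical times.} By \eqref{huisken} and \eqref{err}, the limit $N=\lim_{t\uparrow0}\mu_t(\rho)$ exists. Apply the same formulas to $\rho_{0,R^2}$ between $t$ and $0$, and let first $R\to0$ and then $t\to0$. This gives
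\begin{equation}
1\le\Theta(\mu_0,0)\le N .
\label{dens}
\end{equation}
Put
\[e(s)=\int\exp\Big(-\frac{|x|^2}{32|t|}\Big)w^2d\mu_t+|t|\int\rho\,\Big|H+\frac{x^\perp}{2|t|}\Big|^2d\mu_t .\]
We claim that
\begin{equation}
\int_s^{s+1}e\,ds'\to0\qquad\text{as }s\to\infty .
\label{esmall}
\end{equation}
For the second term this follows from \eqref{huisken}. The contribution of $g$ is $O(|t|^{1/2})$, by \eqref{g8} and H\"older's inequality. The contribution of $A$ has upper limit at most $C\int_B|A|^2d\mu_0$ for every rational ball $B\ni0$, and this is arbitrarily small.

Call a sequence $s_i\to\infty$ \emph{typical} if $e(s_i)\to0$, if $\A(\mu_{t_i})$ is bounded, and if Lemma \ref{split} holds at the corresponding times $t_i$. By \eqref{esmall} and Chebyshev's inequality, a typical sequence can be chosen in any sequence of unit intervals tending to infinity. We can also require any further quantity whose averages over these intervals tend to zero to tend to zero along it.

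Let $\tilde\mu_i$ be $\mu_{t_i}$ dilated by the factor $|t_i|^{-1/2}$. Along a typical sequence, any limit of $\tilde\mu_i$ is integral and satisfies $A=0$ and $x^\perp=0$. It is therefore a finite sum of planes through the origin. Inequality \eqref{quartic} is scale invariant, so its left-hand side is $O(r^4)$ for the limit. Two distinct planes would contribute at least $cr^3$. Hence, along a subsequence,
\begin{equation}
\tilde\mu_i\to N\,\H^2\lfloor_T
\label{plane}
\end{equation}
for a plane $T$. In particular $N$ is an integer.

\emph{Step 2: quantization.} For $\e>0$ put
\[J=\int\rho\,\psi_\e\,d\mu_t,\qquad G=\int\rho\,(|t|\T_\e+\N_\e)\,d\mu_t,\qquad\tilde\e=\e|t|^{-1/2}.\]
These quantities are scale invariant. Along a typical sequence, with any choice of $\tilde\e_i\le1$, we claim:
\begin{itemize}
\item[(a)] if $\tilde\e_i$ is bounded away from $0$, then $J_i\to N^2$;
\item[(b)] if $G_i\to0$, then ${\rm dist}(J_i,\Z)\to0$.
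\end{itemize}
Part (a) follows from \eqref{plane} and the density bound. For (b) we may then assume $\tilde\e_i\to0$, and we work with $\tilde\mu_i$.

Let $x_i$ be a bounded sequence with $\N_{\tilde\e_i}(x_i)\to0$, and blow up at $x_i$ at scale $\tilde\e_i$. Any limit has $A=0$, so it is a finite sum of planes. Each of these planes which meets the open unit ball contains the origin, because $\N_1(0)=0$ in the limit. Hence ${\rm dist}(\psi_{\tilde\e_i}(x_i),\Z)\to0$. Since $G_i\to0$, it follows that ${\rm dist}(\psi_{\tilde\e_i},\Z)\to0$ locally in $\tilde\mu_i$-measure.

Let $f_i=\psi^{\sigma_i}_{\tilde\e_i}$ with $\sigma_i\to0$. By \eqref{grad}, $P\nabla f_i\to0$ locally in $L^2(\tilde\mu_i)$. By \eqref{slice}, for each $j\ge1$ there are levels $\lambda_i\in(j-\frac34,j-\frac14)$ at which the first variation of $\tilde\mu_i\lfloor_{\{f_i>\lambda_i\}}$ tends to zero locally. Along a subsequence these varifolds converge to a stationary integral varifold supported in $T$. The limit is $k_j\H^2\lfloor_T$ with $k_j\in\Z$. The $f_i$ are uniformly bounded, so $J_i\to\sum_jk_j$. This proves (b).

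\emph{Step 3: a barrier for $J$.} For $\e_0>0$ choose $\e(t)=\e_0|t|^{1/4}$. Then $\tilde\e(s)=\e_0\exp(s/4)$ and $|\e'|/\e=1/(4|t|)$. As long as $\tilde\e\le1$, we have $|\e'|\le|t|^{-1/2}$ and
\[\rho^*+|t|^{1/2}|\nabla\rho|^*\le C|t|^{-1}\exp(-|x|^2/16|t|).\]
Proposition \ref{two} with $\phi=\rho$, together with \eqref{heat}, gives
\begin{equation}
J(s_2)-J(s_1)+\frac14\int_{s_1}^{s_2}G\,ds\le C\int_{s_1}^{s_2}(e+\sqrt e)\,ds .
\label{Jineq}
\end{equation}
The right-hand side does not depend on $\e_0$. We deduce two statements, valid for all large $s$ and all $\e_0$ with $\tilde\e(s+1)\le1$:
\begin{itemize}
\item[($\alpha$)] if $J(s)\le N^2-\frac12$, then $J(s+1)\le N^2-\frac12$;
\item[($\beta$)] if $\tilde\e(s+2)>1$, then $J(s)>N^2-\frac12$.
\end{itemize}
Suppose that ($\alpha$) fails along a sequence $s\to\infty$, with $\e_0$ depending on $s$. By \eqref{Jineq} and \eqref{esmall}, $J\to N^2-\frac12$ uniformly on $[s,s+1]$, and $\int_s^{s+1}G\to0$. A typical sequence with $G\to0$ then contradicts (b). For ($\beta$), choose typical $s'\in[s,s+1]$. By \eqref{Jineq} and (a), $J(s)\ge J(s')-o(1)=N^2-o(1)$.

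Iterating ($\alpha$) until ($\beta$) applies, we see that $J(s)>N^2-\frac12$ for all large $s$ and all $\e_0$ with $\tilde\e(s+1)\le1$. Let $\e_0\to0$. Along any typical sequence we obtain, for large $i$,
\begin{equation}
\int\rho\,\theta\,d\mu_{t_i}\ge N^2-\tfrac12 .
\label{full}
\end{equation}

\emph{Step 4: return to the time $t_0$.} We have $\mu_{t_i}=\sum_jjW^j_{t_i}$ with boundedly many terms. By Lemma \ref{split} and \eqref{plane}, the dilated $W^j_{t_i}$ converge along a subsequence to $n_j\H^2\lfloor_T$, where $n_j\in\Z$ and $\sum jn_j=N$. By \eqref{full}, $\sum j^2n_j\ge N^2-\frac12$. This forces $n_N=1$.

Fix a small $\eta>0$. Choose a rational ball $B\ni0$ on which $\int_B|A|^2d\mu_0$ is much smaller than $\eta/C_\eta$. By the Lebesgue point property, we can choose the typical sequence so that the same is true of $\mu_{t_i}$. By \eqref{dens} and the continuity of $\mu_t$ at $0$, there is a ball $B_R=B_R(0)\subset B$ with $\mu_{t_i}(B_R)\le(N+\eta)\pi R^2$ for large $i$.

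Apply \eqref{simon} to $W^N_{t_i}$ between the radii $|t_i|^{1/2}$ and $R$. It gives $W^N_{t_i}(B_R)\ge(1-C\eta)\pi R^2$. Thus the integral varifold $\mu_{t_i}-NW^N_{t_i}$ has mass at most $C\eta R^2$ in $B_R$. By \eqref{simon} and the lower density bound, it vanishes in $B_{R/2}$. Letting $i\to\infty$, we obtain $\mu_0=NW$ in $B_{R/2}$ with $W$ integral. By \eqref{dens}, $\Theta(W,0)=1$. By \eqref{simon} again, $\Theta(W,\cdot)<2$ near $0$. Hence $W=\H^2\lfloor_\Sigma$ near $0$.

The point $x_0$ was arbitrary. So $m$ is locally constant, and $\H^2\lfloor_\Sigma$ has square integrable mean curvature and density one at every point of the compact set $\Sigma$. By \eqref{simon} and compactness, its density ratios tend to $1$ uniformly on $\Sigma$. Every limit in (F) is therefore a stationary integral varifold with density ratios equal to $1$ on its support, and thus a plane of multiplicity one. The lower density bound gives Hausdorff convergence. By Reifenberg's theorem \cite{Reif}, $\Sigma$ is a closed topological surface.
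\end{proof}

\section{Proof of main theorem}

A graph $x_3=f(x',t)$ moves with velocity $H+b^\perp$ exactly when
\begin{equation}
\p_tf=a(\nabla f):\nabla^2f+b(x',f,t)\cdot(-\nabla f,1),\qquad a(\xi)=I-\frac{\xi\otimes\xi}{1+|\xi|^2}.
\label{graph}
\end{equation}
We use White's local regularity theorem \cite{White} in the following form.

\begin{lemma}\label{white}
Let $S^k_t$, $0\le t\le T_k$, be classical flows of closed embedded surfaces with velocity $H+v_k^\perp$, where $1\le T_k\le256$. Suppose that their density ratios are bounded, that their Gaussian ratios at bounded scales are at most $1+o(1)$, and that $\int_0^{T_k}\int_{S^k_t}|v_k|^8\,d\H^2dt\to0$. Then a subsequence either leaves every bounded set, locally uniformly for $t>0$, or converges to a static plane. In the second case the flows converge as single graphs in $C^{1,1/4}$ and in $W^{2,1}_8$, locally in space and locally for $t>0$, up to the final time.
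\end{lemma}

\begin{proof}
Define the regularity radius of a point as the largest radius of a backward parabolic cylinder in which the flow is a single graph with scale invariant $C^{1,1/4}$ norm at most $1$. Suppose that it is not locally bounded below for $t>0$. White's point selection gives dilated flows whose radius is $1$ at the origin and at least $1/2$ on backward neighborhoods exhausting $\{t\le0\}$. Dilation decreases the $L^8$ norm of $v_k$. The interior $W^{2,1}_8$ estimate for \eqref{graph} gives local $C^{1,1/2}$ bounds. The flows thus converge in $C^{1,1/4}$ to a smooth mean curvature flow whose Gaussian ratios are at most $1$. By Huisken's formula this is a static plane, which contradicts the value of the radius at the origin.

The same compactness argument, without dilation, now gives the convergence in $C^{1,1/4}$. The interior estimate then gives the convergence in $W^{2,1}_8$.
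\end{proof}

We return to the limit constructed in Proposition \ref{limit}.

\begin{prop}\label{forward}
For a.e.\ $t_0\in\mathcal G$ there is $\tau>0$ such that $\mu_t=\sum_jm_j\H^2\lfloor_{\G_j(t)}$ for $t_0<t<t_0+\tau$. Here the $m_j$ are constant positive integers, and the $\G_j(t)$ are finitely many disjoint closed connected embedded surfaces. Locally they are graphs of solutions of \eqref{graph} with $b=u$, which belong to $W^{2,1}_q$ for all $q<\infty$.
\end{prop}

\begin{proof}
Take $t_0$ as in Proposition \ref{sep}, and translate it to $0$.

\emph{Step 1: localization.} For a.e.\ $t>0$, the density of $\mu^i_t$ is at least $1$ on its support. By \eqref{huisken} and \eqref{err}, every $x\in\spt\mu^i_t$ then satisfies $\mu^i_0(\rho_{x,t})\ge1-Ct^{1/4}$. Fix a small $\tau$, a time $t'\in(0,\tau)$, and a bounded set. For large $i$ and a.e.\ $t\in[t',\tau]$, the part of $\spt\mu^i_t$ in that set lies within $C\sqrt t$ of $\spt\mu_0$. We may therefore treat each of the finitely many components of $\spt\mu_0$ separately, using cutoff functions whose gradients vanish on these supports. Let $\Sigma$ now denote one component.

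\emph{Step 2: two barriers.} By the Jordan--Brouwer theorem, $\Sigma$ is the common boundary of two domains. By (F), for $x\in\Sigma$ and small $r$, the ball $B_r(x)$ contains two approximate half-balls disjoint from $\Sigma$. The unordered pair of domains containing them is locally constant in $(x,r)$, hence constant. Each domain occurs for some $(x,r)$, so the two half-balls always lie in different domains. Consequently, the blow-ups of the signed distance function $d$ of $\Sigma$ are linear functions with unit gradient.

For small $r$, put $O^\pm=\{\pm\zeta_r*d>2r\}$ and $S^\pm=\p O^\pm$. These are smooth closed surfaces, and $r\le|d|\le3r$ on them. At scale $r$ they are smoothly close to planes parallel to the plane approximating $\Sigma$. Comparing their area with that of $\Sigma$ at this scale and using (F), we find that $\H^2(S^\pm\cap B_R(x))\le(1+o(1))\pi R^2$, uniformly in $x$, as $r,R\to0$.

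By Step 1, we can choose $t'\in(0,r^2)$ so that, for large $i$, the measure $\mu^i_{t'}$ does not charge $O^+\cup O^-$ near $\Sigma$. In Steps 2--4 we measure time from $t'$. Let $S^\pm_t=\p O^\pm_t$ be the classical flows of $S^\pm$ with velocity $H+b_i^\perp$. They exist for a short time, because $b_i$ is smooth in $x$ and Lipschitz in $t$.

As in \eqref{ep1}, the formulas \eqref{huisken} and \eqref{err} bound their density ratios. The same formulas then keep their Gaussian ratios at small scales as close to $1$ as we wish, provided that $t\le\tau$ and that $\tau$ and $r$ are small. This is uniform in $i$. By \eqref{trace}, the norm of $b_i$ in $L^8(d\H^2\lfloor_{S^\pm_t}dt)$ is bounded. After parabolic dilation by $t^{-1/2}$ it is $O(t^{1/4})$.

Lemma \ref{white} therefore applies at scale $\sqrt t$, around every point and for every time $t\le\tau$ of existence. The resulting $C^{1,1/4}$ estimates and parabolic regularity show that the flows exist on $[0,\tau]$, with $\tau$ independent of $i$ and $r$. They also show that the flows move by at most $\eta\sqrt t$ during $[0,t]$, where $\eta$ is as small as we wish.

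\emph{Step 3: the barriers stay close.} Let $\mathfrak d(t)$ be the Hausdorff distance between $S^+_t$ and $S^-_t$. Then $\mathfrak d(r^2)\le8r$. We claim that, if $\mathfrak d(t)\le8\sqrt t$ and $t<\tau$, then
\begin{equation}
\mathfrak D:=\sup\{\mathfrak d(\bar t):t\le\bar t\le\min(256t,\tau)\}\le4\mathfrak d(t).
\label{gap}
\end{equation}
Dilate so that $t=1$, and center the coordinates at a point where $\mathfrak D$ is attained. The flows are at bounded distance from each other. By Lemma \ref{white}, they are graphs of functions $f^\pm$ over a common plane, on a cylinder $\{|x'|<L\}$ over the time interval in question. Here $L$ is fixed and large, while $\|\nabla f^\pm\|_\infty$ and $\|\nabla^2f^\pm\|_{L^8}$ are as small as we wish.

Put $h=f^+-f^-$, so that $|h|\le2\mathfrak d$. Let $b_i'$ be the horizontal part of $b_i$. Since $\dv b_i=0$, the difference of the transport terms in \eqref{graph} is
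\[-\dv\int_{f^-}^{f^+}b_i'\,dx_3=-\dv(Uh),\qquad U=\int_0^1b_i'(x',f^-+\lambda h,t)\,d\lambda .\]
Thus, with $a=a(\nabla f^+)$,
\[\p_th=\dv(a\nabla h)+c\cdot\nabla h-\dv(Uh),\qquad|c|\le C(|\nabla^2f^+|+|\nabla^2f^-|).\]
The field $U$ is also small in $L^8$, by \eqref{trace} applied on the intermediate graphs.

Consider $\varphi=\pm h-2\mathfrak d(1)-2\mathfrak DL^{-2}(|x'|^2+4t)$. It is nonpositive on the parabolic boundary of the cylinder. Since ${\rm tr}\,a\le2$, it satisfies
\[\p_t\varphi-\dv(a\nabla\varphi)-c\cdot\nabla\varphi\le\dv F+F_0,\qquad\|F\|_{L^8}+\|F_0\|_{L^8}\le\eta\mathfrak D,\]
with $\eta$ as small as we wish. The maximum estimate for divergence form equations \cite[Chapter III, \S7]{LSU} gives $\varphi\le C_L\eta\mathfrak D$. Evaluating at $x'=0$, we obtain
\[\mathfrak D\le2\mathfrak d(1)+(2048L^{-2}+C_L\eta)\mathfrak D .\]
Choosing first $L$ and then $\eta$ proves \eqref{gap}. Iteration yields
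\begin{equation}
\mathfrak d(t)\le Cr^{1/2}t^{1/4}\qquad(r^2\le t\le\tau).
\label{thin}
\end{equation}
By continuity in $t$, the complement of $O^+_t\cup O^-_t$ is the region between the two graphs in each of these cylinders. It therefore lies within $2\mathfrak d(t)$ of $S^+_t$.

\emph{Step 4: avoidance.} Near $\Sigma$, the measure $\mu^i_t$ does not charge $O^\pm_t$. Here constants may depend on $i$ and $r$. Let $d_\pm$ be the signed distance to $S^\pm_t$, positive in $O^\pm_t$. Near $S^\pm_t$ we have
\[|\p_td_\pm+b_i\cdot\nabla d_\pm-\Delta d_\pm|\le C|d_\pm|,\qquad|P^\perp:\nabla^2d_\pm|\le C|P\nabla d_\pm|^2 .\]
Let $\phi$ be a nondecreasing function of $d_\pm$ which equals $(d_\pm)_+^4$ near $S^\pm_t$ and is locally constant outside a tubular neighborhood. Where $\phi=d_\pm^4$,
\[\p_t\phi+b_i^\perp\cdot\nabla\phi-P:\nabla^2\phi\le Cd_\pm^4+Cd_\pm^3|P\nabla d_\pm|-12d_\pm^2|P\nabla d_\pm|^2\le C\phi .\]
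Elsewhere the bound by $C\phi$ is immediate. Multiply $\phi$ by the cutoff of Step 1. Then \eqref{brakke} and Gronwall's lemma give $\mu^i_t(\phi)=0$.

\emph{Step 5: the limit.} Let $r\to0$, with $i=i(r)\to\infty$ fast enough. By Step 2, a subsequence of $S^+_t$ converges in $C^1$, locally for $t\in(0,\tau)$, to a family $S_t$ of closed embedded surfaces. The $L^q$ traces of $b_i$ are bounded for every $q$, so the graph functions are locally bounded in $W^{2,1}_q$. By \eqref{trconv}, which also holds on these surfaces, the limit solves \eqref{graph} with $b=u$. By Step 4 and \eqref{thin}, $\spt\mu_t\subset S_t$ near $\Sigma$.

By Proposition \ref{sep} and invariance of domain, for a.e.\ $t$ the measure $\mu_t$ is an integer multiple $m_j(t)\ge0$ of area on each component $\G_j(t)$ of $S_t$. The area of $\G_j(t)$ is continuous in $t$. Using \eqref{brakke} with a function equal to $1$ near $\G_j(t)$, we see that the integer $m_j(t)$ is nonincreasing on this set of times. After decreasing $\tau$, it is constant. The representation then holds for every $t$, because by \eqref{brakke} $\mu_t$ lies between its one-sided limits. We discard the components with $m_j=0$.
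\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal R$ be the union of the intervals $(t_0,t_0+\tau)$ of Proposition \ref{forward}, chosen inside $\mathcal G$. It is open. If $t_0$ is one of these times and $t_0\notin\mathcal R$, then $t_0$ is the left endpoint of a component of $\mathcal R$. There are only countably many such times, so $\mathcal R$ has full measure. Parts (i) and (ii) are contained in Proposition \ref{limit}.

On compact subintervals of $\mathcal R$ we have $H\in L^q(d\mu_tdt)$ and $u\in L^\infty_tL^q_x$ for all large $q$. Write $u$ by Duhamel's formula with the force $H\mu_t-\dv(u\otimes u)$. The Oseen kernel satisfies the usual bounds, beginning with $C(|x|+\sqrt t)^{-3}$, and the measure $d\mu_tdt$ gives mass at most $Cr^4$ to parabolic balls of radius $r$. By H\"older's inequality, the two potentials are locally of class $C^{1-4/q}$ and $C^{1-5/q}$ respectively. Hence $u$ is locally of class $C^\alpha$ for every $\alpha<1$. Away from the surfaces it is a bounded solution of the unforced Navier--Stokes equations, so it is smooth in $x$ by Serrin's theorem \cite{Serrin}. This proves (v).

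The coefficients and the transport term in \eqref{graph} are now H\"older continuous. Schauder theory shows that the $\G_j$ are of class $C^{2,\alpha}$ and solve \eqref{law} classically.

It remains to identify the phase. By \eqref{phase} in the limit, $\chi$ has the initial value required in (iii), and
\[\p_t\chi+\dv(\chi u)=f\,d\mu_tdt\qquad\text{with }f\in L^2(d\mu_tdt).\]
Together with $|\nabla\chi_t|\le\mu_t$, this shows that $\chi$ is locally constant in $\R^3\times\mathcal R$ away from the surfaces. Moreover $\chi_t\in L^1$, by the isoperimetric inequality for the approximations. Hence $\chi_t$ is the characteristic function of a bounded open set $\O^+(t)$ whose boundary is a union of some of the $\G_j(t)$. This completes (iv).

Since these surfaces satisfy \eqref{law}, the transport theorem gives $f\mu_t=H\cdot n\,\H^2\lfloor_{\p\O^+(t)}$ for a.e.\ $t\in\mathcal R$. The complement of $\mathcal R$ is a null set, and (iii) follows.
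\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} H. Abels and M. Moser, \emph{Well-posedness of a Navier--Stokes/mean curvature flow system}, arXiv:1705.10832.

\bibitem{Allard} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{BK} R. H. Bamler and B. Kleiner, \emph{On the Multiplicity One Conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{Brakke} K. A. Brakke, \emph{The Motion of a Surface by its Mean Curvature}, Princeton University Press, 1978.

\bibitem{HL} S. Hensel and Y. Liu, \emph{The sharp interface limit of a Navier--Stokes/Allen--Cahn system with constant mobility: convergence rates by a relative energy approach}, SIAM J. Math. Anal. 55 (2023).

\bibitem{Hersh} O. Hershkovits, \emph{Mean curvature flow of Reifenberg sets}, Geom. Topol. 21 (2017), 441--484.

\bibitem{HW} O. Hershkovits and B. White, \emph{Non-fattening of mean curvature flow at singularities of mean convex type}, arXiv:1704.00431.

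\bibitem{HMW} D. Hoffman, F. Mart\'in and B. White, \emph{Expanders for mean curvature flow and counterexamples to Ilmanen's genus-reduction conjecture}, arXiv:2605.09657.

\bibitem{Huisken} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. 2 (1998), 127--133.

\bibitem{Hutch} J. E. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986), 45--71.

\bibitem{Ilmanen} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces} (1995), arXiv:2601.21133.

\bibitem{KT} K. Kasai and Y. Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, arXiv:1111.0824.

\bibitem{Kinnunen} J. Kinnunen, \emph{The Hardy--Littlewood maximal function of a Sobolev function}, Israel J. Math. 100 (1997), 117--124.

\bibitem{KS} E. Kuwert and R. Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. 160 (2004), 315--357.

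\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{Leray} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934), 193--248.

\bibitem{LST} C. Liu, N. Sato and Y. Tonegawa, \emph{Two-phase flow problem coupled with mean curvature flow}, arXiv:1102.4054.

\bibitem{LT} Y. Liu and Y. Tonegawa, \emph{The sharp interface limit of the two-dimensional Navier--Stokes/Allen--Cahn system as a Brakke flow}, arXiv:2611.04631.

\bibitem{Maekawa} Y. Maekawa, \emph{On a free boundary problem for viscous incompressible flows}, Interfaces Free Bound. 9 (2007), 549--589.

\bibitem{MZ} N. G. Meyers and W. P. Ziemer, \emph{Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math. 99 (1977), 1345--1360.

\bibitem{Reif} E. R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.

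\bibitem{Serrin} J. Serrin, \emph{On the interior regularity of weak solutions of the Navier--Stokes equations}, Arch. Rational Mech. Anal. 9 (1962), 187--195.

\bibitem{Simon} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem{SWX} A. Sun, Z. Wang and J. Xue, \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, arXiv:2612.16874.

\bibitem{White} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.

\end{thebibliography}

\end{document}
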